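# The Gibbs Phase Rule at Every Temperature for Long-Range $q$-state Models. Clock and Potts Models with Random Fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $q$-state models on $\mathbb Z^d$, $d\ge1$, whose slowest interaction is a ferromagnetic power law with exponent $d<\alpha<d+1$. The remaining interaction is arbitrary, apart from invariance under coordinate reflections. We prove that, at any temperature where the pure phases have finitely many magnetizations, coexistence is stable and the nearby phase diagram obeys the Gibbs phase rule. The perturbations may be many-body, need no symmetry, and may include weak random fields when $\alpha<3d/2$. As an application, the long-range Potts and clock models keep at least $q$ phases in a weak random field at every temperature below the critical one.

## 1 Introduction

The Gibbs phase rule predicts that $N$ phases coexist on a set of codimension $N-1$ in the space of interactions. Ruelle [24] proposed a theory of this kind at arbitrary temperature, but coexistence is unstable in spaces of interactions that are too large [8]. The main positive result is Pirogov–Sinai theory [22, 26], which is perturbative. Park [20] extended it to power laws with $\alpha>3d+1$.

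For slower decay, Affonso, Bissacot, Faria and Welsch [1] used multiscale contours to prove low-temperature symmetry breaking in $q$-state models for all $\alpha>d\ge2$. They also treated decaying fields and, for $d\ge3$, random fields, and they raised the problem of a Pirogov–Sinai theory for these exponents. Related low-temperature results concern one-dimensional lattice gases [18] and spin-flip symmetric perturbations of the Ising model [25]. Infrared bounds [13, 6] hold at all temperatures, but require the whole Hamiltonian to be reflection positive.

We prove the phase rule for $d<\alpha<d+1$ with no assumption on the temperature and no Peierls condition.

*Models.* Put $s=\alpha-d\in(0,1)$, and let $|y|$ be the $\ell_1$ or the Euclidean norm. Fix a map $v$ from $\mathbb Z_q$ to the unit ball of a Euclidean space, and write $v_x=v(\sigma_x)$. A *model* $\mathfrak a=(T,J,\Phi,\varepsilon)$ has temperature $T$ and formal Hamiltonian
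$$H=\sum_{\{x,y\}}J(x-y)|v_x-v_y|^2+\sum_{X\Subset\mathbb Z^d}\Phi_X(\sigma)-\varepsilon\sum_x h_{x,\sigma_x}.$$
The vectors $h_x\in\mathbb R^q$ are i.i.d., centered and sub-Gaussian, with joint law $\mathbb P$. The coupling $J$ is even with $J(0)=0$, the interaction $\Phi$ is translation invariant, and the norms
$$\|J\|=\sup_{y}|y|^\alpha|J(y)|+\sup_{|y-y'|=1}|y|^{\alpha+1}|J(y)-J(y')|,\qquad \|\Phi\|=\sum_{X\ni0}(1+\operatorname{diam}X)^s\|\Phi_X\|_\infty$$
are finite. These norms define the distance between models. **We always take $\varepsilon=0$ unless $\alpha<3d/2$**; this is a restriction only for $d=1$.

A model is *reflective* if $J(y)$ is a positive multiple of $|y|^{-\alpha}$ and $\Phi$ is invariant under each reflection $x_i\mapsto-x_i$. No sign or size condition is imposed on $\Phi$. The Potts and clock models are reflective, with $v$ taking values in the vertices of a regular simplex or polygon.

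*Phases.* For $T>0$, a *state* is a translation invariant law of $(h,\sigma)$ with marginal $\mathbb P$, under which the conditional law of $\sigma$ given $h$ is almost surely a Gibbs measure. A *phase* is an ergodic state. We denote a state by its spin marginal $\nu$, and its *magnetization* is $\nu(v_0)$. For $\varepsilon=0$ these marginals are the ergodic Gibbs measures. For $T=\varepsilon=0$, the phases are the ergodic measures of minimal energy density.

Throughout, $\mathfrak a_0$ is a reflective model with $\varepsilon=0$ and any temperature $T_0\ge0$, and $\mathcal M$ is the set of magnetizations of its phases.

**Theorem 1.1.** *Let $\mathfrak a_n\to\mathfrak a_0$ with $T_n>0$. Let $\nu_n$ be a phase of $\mathfrak a_n$, and suppose $\nu_n\to\nu$ weakly. Assume that either*

1. *the models $\mathfrak a_n$ are reflective, or*
2. *the set $\mathcal M$ is finite.*

*Then $\nu$ is a mixture of phases of $\mathfrak a_0$ that all have the same magnetization.*

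That $\nu$ is a mixture of phases is classical. The point is that a perturbation cannot create phases with intermediate magnetizations. Write $e_\Psi(\nu)=\sum_{X\ni0}\nu(\Psi_X)/|X|$.

**Theorem 1.2 (Gibbs phase rule).** *Suppose $\mathcal M=\{m_1,\dots,m_N\}$. Let $\Psi_1,\dots,\Psi_{N-1}$ be interactions of finite norm, and put $a(\nu)=-(e_{\Psi_l}(\nu))_{l<N}$. Assume that they lift the degeneracy: $a$ takes a single value $a_i$ on the phases of magnetization $m_i$, and $a_1,\dots,a_N$ are affinely independent.*

*For every small $\eta>0$ there are $\rho>0$ and a neighborhood of $\mathfrak a_0$ with the following property. For each model $\mathfrak a$ in it with $T>0$, there is a bi-Lipschitz homeomorphism $(f_1,\dots,f_{N-1})$ of $\mathbb R^{N-1}$ such that, with $f_N=0$ and $\Phi$ replaced by $\Phi+\sum_l\lambda_l\Psi_l$, $|\lambda|\le\rho$:*

1. *every phase has magnetization within $\eta$ of some $m_i$;*
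2. *a phase with magnetization within $\eta$ of $m_i$ exists if and only if $f_i(\lambda)=\max_j f_j(\lambda)$.*

*The unique point $\lambda^*(\mathfrak a)$ of $N$-fold coexistence is Lipschitz in $\mathfrak a$ and tends to $0$ as $\mathfrak a\to\mathfrak a_0$.*

If the $m_i$ are affinely independent, the $\Psi_l$ can be taken to be uniform fields. The choice $T_0=0$ gives the low-temperature phase diagram, also when the ground states are aperiodic or have positive entropy.

*Random fields.* Order at low temperature is known for the nearest-neighbor Potts model [11] and the long-range Potts model [1] in $d\ge3$, and for the long-range Ising model [2, 9]. Ding, Liu and Xia [10] reached the whole ordered regime of the nearest-neighbor Ising model. Let $\beta=1/T$, and let $\beta_c$ be the threshold for nonzero magnetization under monochromatic boundary conditions at $\varepsilon=0$.

**Theorem 1.3.** *Let $d\ge1$, $q\ge2$ and $d<\alpha<\min\{d+1,3d/2\}$. Consider the long-range Potts or clock model with independent standard Gaussian fields $h_{x,r}$. For every $\beta>\beta_c$ and all small $\varepsilon$, almost surely there are at least $q$ mutually singular Gibbs measures.*

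The proofs compare an invariant measure with measures built by cutting out a block and tiling space with independent copies of it. Several ingredients are borrowed. Chessboard estimates and Gaussian domination come from [13]. Reflecting the energy of a coarse-grained profile appears in [17], and the coarse-graining goes back to [19]. Comparing block magnetizations across scales is due to Dyson [12]; see also [18]. Restricted free energies are in the spirit of [26], and joint states in that of [4].

Section 2 sets up a variational principle that includes the disorder, and Section 3 defines the tilings. Section 4 contains the two main estimates. Theorems 1.1 and 1.2 are proved in Section 5, and the applications in Section 6. Section 7 discusses the range of exponents.

## 2 Preliminaries

Models are taken near $\mathfrak a_0$, so $J(y)\asymp|y|^{-\alpha}$. Constants $c,C>0$ depend only on $\mathfrak a_0$, $v$ and $\mathbb P$. We write $Q_L=\{0,\dots,L-1\}^d$, and $\operatorname{avg}$ for a normalized sum.

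Let $\nu$ be translation invariant. Let $M_L$ be the mean of $v$ over $Q_L$, and $M_\infty$ its ergodic limit. Define $\varrho$ on $[-\pi,\pi]^d$ by $\nu(v_0\cdot v_y)=\int e^{ip\cdot y}d\varrho$. With $K_L(p)=|\operatorname{avg}_{x\in Q_L}e^{ip\cdot x}|^2$,
$$\nu|M_L-M_\infty|^2=\int_{p\ne0}K_L\,d\varrho .$$
We have $K_L\le C(L|p|)^{-2}$ and $1-K_L\le C(L|p|)^2$, and $K_L\ge c$ for $L|p|\le1$. The energy density of the long-range term is
$$\mathcal E(\nu)=\tfrac12\sum_yJ(y)\,\nu|v_0-v_y|^2=\int\psi\,d\varrho,\qquad \psi(p)=\sum_yJ(y)(1-\cos p\cdot y).$$

We use the following standard facts [15, 4]. For $T>0$ the states form a nonempty compact convex set, which has a closed graph as the model varies. The ergodic components of a state are phases. For $\varepsilon=0$, the phases are the ergodic minimizers of the free energy density, and the ergodic components of any minimizer are phases.

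We absorb the disorder into the entropy, as is done for random utilities in [14]. For a function $G$ and a probability $\mu$ on $\mathbb Z_q^\Lambda$, put
$$\Pi_\Lambda(G)=T\,\mathbb E\log\sum_\sigma\exp\frac1T\Big(G(\sigma)+\varepsilon\sum_{x\in\Lambda}h_{x,\sigma_x}\Big),\qquad S_\Lambda(\mu)=\inf_G\{\Pi_\Lambda(G)-\mu(G)\}.$$
For $\varepsilon=0$ this is $T$ times the Shannon entropy. For $T=\varepsilon=0$ we set $S_\Lambda=0$.

**Lemma 2.1.**

(a) *$S_\Lambda$ is concave, upper semicontinuous and invariant under permutations of sites. Also $0\le S_\Lambda\le C(T+\varepsilon)|\Lambda|$, and $S_\Lambda/|\Lambda|$ is uniformly Lipschitz in $(T,\varepsilon)$.*

(b) *$S$ is subadditive over disjoint sets, and additive for product measures.*

(c) *For a mixture of $\mathcal N$ measures,*
$$S_\Lambda\Big(\sum w_i\mu_i\Big)\le\sum w_iS_\Lambda(\mu_i)+T\log\mathcal N+C\varepsilon\sqrt{|\Lambda|\log\mathcal N}.$$

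*Proof.* (a) The first assertions follow from the definition. Since the fields are centered, $\Pi_\Lambda(G)\ge\max G$. The derivatives of $\Pi_\Lambda$ in $T$ and $\varepsilon$ are bounded by $C|\Lambda|$. These facts give the remaining assertions.

(b) Restricting to $G=G_1+G_2$ gives subadditivity. For the converse, freeze the fields in $\Lambda_1$ and apply $\Pi_{\Lambda_2}(\cdot)\ge\mu_2(\cdot)+S_{\Lambda_2}(\mu_2)$ to $T$ times the logarithm of the sum over $\sigma_{\Lambda_1}$. Then average over the frozen fields and apply the same inequality in $\Lambda_1$. This gives $\Pi(G)\ge\mu_1\otimes\mu_2(G)+S_{\Lambda_1}(\mu_1)+S_{\Lambda_2}(\mu_2)$.

(c) Take nearly optimal $G_i$ for $\mu_i$, normalized by $\Pi_\Lambda(G_i)=0$. Let $Y_i$ be the centered variable whose expectation defines $\Pi_\Lambda(G_i)$. Replacing $h_x$ by $h_x'$ changes $Y_i$ by at most $\varepsilon|h_x-h'_x|_\infty$. The martingale method therefore gives $\mathbb Ee^{tY_i}\le e^{Ct^2\varepsilon^2|\Lambda|}$. For $G=\max_iG_i$,
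$$\Pi_\Lambda(G)\le T\log\mathcal N+\mathbb E\max_iY_i\le T\log\mathcal N+C\varepsilon\sqrt{|\Lambda|\log\mathcal N}.$$
Since $\mu_i(G)\ge\mu_i(G_i)$, the claim follows. ∎

By subadditivity, $\mathcal S(\nu)=\lim_LL^{-d}S_{Q_L}(\nu)=\inf_LL^{-d}S_{Q_L}(\nu)$ exists. Define
$$F=\mathcal E+e_\Phi-\mathcal S,\qquad \mathcal F=F-\min F\ge0 .$$
The functional $F$ is lower semicontinuous in $\nu$, and Lipschitz in the model uniformly in $\nu$.

**Lemma 2.2.** *For $T>0$, every state minimizes $F$. If $P(\lambda)=-\min F$ for the interaction $\Phi+\sum\lambda_l\Psi_l$, then $\partial P(\lambda)$ is the convex hull of the values of $a$ on the phases at $\lambda$.*

*Proof.* Let $H_\Lambda$ collect the nonrandom terms inside a cube $\Lambda$. Every $\nu$ satisfies $S_\Lambda(\nu)-\nu(H_\Lambda)\le\Pi_\Lambda(-H_\Lambda)$.

For a state, the conditional law $\mu_h$ on $\Lambda$ is at most $e^{o(|\Lambda|)}$ times the Gibbs distribution with free boundary conditions. This bounds the Shannon entropy of $\mu_h$ from below. Inserting $\mu_h$ in the finite Gibbs variational inequality and averaging over $h$ gives, for every $G$,
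$$\Pi_\Lambda(G)-\nu(G)\ge\Pi_\Lambda(-H_\Lambda)+\nu(H_\Lambda)-o(|\Lambda|).$$
So states attain the upper bound asymptotically, and minimize $F$.

It follows that $a$ maps the states at $\lambda$ onto a compact convex subset of $\partial P(\lambda)$. A limit of states at $\lambda+te$, as $t\downarrow0$, is a state at $\lambda$ for which $a\cdot e$ is at least the derivative of $P$ in direction $e$. The two sets therefore coincide. Ergodic decomposition finishes the proof. ∎

## 3 Tilings

Fix $L$, an invariant $\nu$, and a partition of the configuration space into $\mathcal N$ events $E$. Put $\mu_E=\nu(\cdot\mid E)$. Fill the blocks $Q_L+Lz$ with independent samples of $\sigma|_{Q_L}$ under $\mu_E$, in one of two ways.

- *Mirror tiling:* reflect the sample in block $z$ in every coordinate for which $z_i$ is odd.
- *Cyclic tiling:* translate each sample modulo $L$ by an independent uniform vector.

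Then translate the whole configuration by a uniform vector of $Q_{2L}$. The result is an invariant measure $\nu^E$. Put
$$\omega_\Phi(L)=\sum_{X\ni0}\|\Phi_X\|_\infty\min\{1,\operatorname{diam}X/L\}.$$
Summing geometric series and using dominated convergence,
$$\sum_{j\ge j_0}2^{js}\omega_\Phi(2^j)\le C\|\Phi\|,\quad\text{and the left side tends to $0$ as } j_0\to\infty. \tag{3.1}$$

**Lemma 3.1.** *For cyclic tilings, and for mirror tilings when $\Phi$ is reflection invariant,*
$$\sum_E\nu(E)(e_\Phi-\mathcal S)(\nu^E)\le(e_\Phi-\mathcal S)(\nu)+C\Big(\omega_\Phi(L)+\frac{\log\mathcal N}{L^d}+\varepsilon\sqrt{\frac{\log\mathcal N}{L^d}}\Big).$$

*Proof.* Lemma 2.1(a, b) gives $\mathcal S(\nu^E)\ge L^{-d}S_{Q_L}(\mu_E)$. Now use Lemma 2.1(c) and $S_{Q_L}(\nu)\ge L^d\mathcal S(\nu)$.

A set $X$ is cut by a block face, or by the image of a face under a cyclic translation, with probability at most $C\operatorname{diam}X/L$. If it is not cut, its spins, averaged over $E$, are distributed as under $\nu$, up to a reflection in the mirror case. This bounds the change in $e_\Phi$. ∎

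## 4 Energy Bounds

### 4.1 Reflective models

We allow the damped coupling $J(y)e^{-t|y|_1}$, $0\le t\le1$. In this subsection $J$, $\psi$ and $F$ refer to it. Uniformly in $t$, its norm is bounded and
$$\psi(p)\asymp\sum_yJ(y)\min\{1,|p|^2|y|^2\}\asymp\min\{|p|^s,\,t^{s-2}|p|^2\}. \tag{4.1}$$

It is also reflection positive. That is, for a reflection $\vartheta$ in a half-integer coordinate plane, the kernel $J(x-\vartheta y)$ is positive semidefinite on a half-space. This holds for $|y|^{-\alpha}$ in both norms and for $e^{-t|y|_1}$, and it passes to periodizations on even tori [13, 5]. It is preserved under products by Schur's theorem.

**Proposition 4.1.** *For a reflective model with damping $t\le1/L$, every divisor $r$ of $L$ and every invariant $\nu$,*
$$\mathcal F(\nu)\ge c\int\psi K_L\,d\varrho-C\Big(\frac{r^{1-s}}L+\frac{\log 2r}{r^d}+\varepsilon\sqrt{\frac{\log2r}{r^d}}+\omega_\Phi(L)\Big).$$

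*Proof. Step 1: a chessboard inequality.* For a periodic vector field $w$, let
$$\mathcal E(w)=\tfrac12\operatorname{avg}_x\sum_yJ(y)|w_x-w_{x+y}|^2.$$
For a block $Q$ of the $L$-grid, let $w^Q$ be obtained by repeatedly reflecting $w|_Q$ in block faces. We claim that, on a torus of side $2^nL$,
$$\Theta(w):=\mathcal E(w)-\operatorname{avg}_Q\mathcal E(w^Q)\ge0 .$$

Split the torus in halves along block faces, and let $w^\pm$ be the symmetric extensions of the two halves. Then $\Theta(w)-\frac12(\Theta(w^+)+\Theta(w^-))$ is a positive multiple of the reflection positive form evaluated at $w-w\circ\vartheta$, so it is nonnegative.

Minimize $\Theta$ over the finitely many fields that agree on each block with one of the $w^Q$. Both symmetric extensions of a minimizer are minimizers. Repeated doubling produces some $w^Q$, at which $\Theta=0$. This proves the claim.

*Step 2: a gain.* Let $g$ be equal, on each block, to the mean of $v$ over that block. Apply Step 1 to $w=v-\xi g$, with $\xi\in\mathbb R$, restricted to a large torus. Since $g^Q$ is constant, $\mathcal E(w^Q)=\mathcal E(v^Q)$. Taking expectations and letting $n\to\infty$,
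$$\nu\big(\mathcal E(v^{Q_L})\big)\le\mathcal E(\nu)-2\xi\int\psi K_L\,d\varrho+\xi^2\int\tilde\psi K_L\,d\varrho .$$
Here $\tilde\psi(p)=\sum_yJ(y)\operatorname{avg}_{x\in Q_L}(1-\cos p\cdot Y)$, where $Y\in L\mathbb Z^d$ is the corner of the block containing $x+y$.

If $|y|\ge L$, then $|Y|\le C|y|$, so these terms contribute at most $C\psi$ by (4.1). If $|y|<L$, then $|Y|\le CL$, and $Y\ne0$ for a fraction at most $C|y|/L$ of the sites $x$. As $s<1$, these terms contribute at most $CL^{-s}\min\{1,L^2|p|^2\}\le C\psi$. A small constant $\xi$ thus gives
$$\nu\big(\mathcal E(v^{Q_L})\big)\le\mathcal E(\nu)-c\int\psi K_L\,d\varrho. \tag{4.2}$$

*Step 3: a competitor.* Divide $Q_L$ into cells of side $r$, and partition configurations by the means of $v$ in all cells. Then $\log\mathcal N\le C(L/r)^d\log2r$.

Given $E$, compare the unshifted mirror tiling with the field $v^{Q_L}$ made from a single sample of $\mu_E$. They have the same law in each block and the same deterministic cell means. Their mean energies differ only through the terms $J(x-y)v_x\cdot v_y$ with $x,y$ in different blocks.

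In those terms, replace $x$ and $y$ in the argument of $J$ by the corners of their cells. The two sums then agree. With $z=x-y$, each coupling changes by at most $C|z|^{-\alpha}\min\{1,r/|z|\}$. The error per site is at most
$$C\sum_z\frac{|z|}L|z|^{-\alpha}\min\{1,r/|z|\}\le Cr^{1-s}/L .$$
Combine this with (4.2), Lemma 3.1 and $\mathcal F(\nu^E)\ge0$. ∎

**Corollary 4.2.** *There is $\kappa>0$ such that every minimizer of $F$ in this setting satisfies, for $\ell\ge1$ and $2^{j_0}\le1/t$,*
$$\int_{p\neq0}K_\ell\min\{1,|p|/t\}^2d\varrho\le C\Big(2^{-\kappa j_0}+\sum_{i\ge j_0}2^{is}\omega_\Phi(2^i)+(2^{j_0}/\ell)^2\Big).$$
*Here $t=2^{-j}$, or $t=0$ and the minimum is read as $1$.*

*Proof.* Choose $\theta<1$ with $\theta d>s$, and with $\theta d>2s$ if $s<d/2$. Take $L=2^i\le1/t$ and $r=2^{\lfloor\theta i\rfloor}$. Proposition 4.1 gives
$$2^{is}\int\psi K_L\,d\varrho\le C2^{-\kappa i}+C2^{is}\omega_\Phi(2^i).$$
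By (4.1), $2^{is}\psi K_L\ge c$ on $2^{-i-1}<|p|\le2^{-i}$. For $L=1/t$ it is also at least $c(|p|/t)^2$ on $|p|\le t$. Sum over $i\ge j_0$, and use $K_\ell\le C(2^{j_0}/\ell)^2$ for $|p|>2^{-j_0}$. ∎

### 4.2 Perturbations without symmetry

Assume now that $\mathcal M=\{m_1,\dots,m_N\}$. Mirror tilings are no longer available, and a cyclic tiling can cost as much as it gains. We use Corollary 4.2 only to start an induction on scales.

Let $\ell$ be odd, and let $u_x$ be the mean of $v$ over the cube of side $\ell$ centered at $x$. Its spectral measure is $\varrho_u=K_\ell\varrho$. Constants are independent of $\ell$ unless written $C_\ell$. Put
$$\Lambda_j=Q_{2^j},\quad b_j=2^{-js},\quad \pi_j(y)=e^{-|y|_1/2^j},\quad \gamma(y)=\nu|u_0-u_y|^2,\quad W=\nu\big(\operatorname{dist}(u_0,\mathcal M)^2\big).$$
Define the *truncated excess free energy*
$$\mathcal F_j=\mathcal F-I_j,\qquad I_j=\tfrac12\sum_yJ(y)(1-\pi_j(y))\gamma(y)+b_jW .$$
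For a cube $\Lambda$, set
$$\Delta(\Lambda)=\min_i\operatorname{avg}_{x\in\Lambda}|u_x-m_i|^2\le4,\qquad D_j=\nu(\Delta(\Lambda_j)).$$
The smallest minimizing index is the *type* of $\Lambda$.

**Proposition 4.3.** *For every small $\eta>0$ there are $\ell$, $j_*$ and a neighborhood of $\mathfrak a_0$ in which*
$$\mathcal F_j(\nu)\ge-\eta b_j\quad\text{for all invariant }\nu \tag{H$_j$}$$
*for every $j\ge j_*$.*

We begin with elementary bounds. Using the point of $\mathcal M$ nearest to $u_{x'}$ and averaging over $x'$,
$$\Delta(\Lambda)\le2\operatorname{avg}_{x,x'\in\Lambda}|u_x-u_{x'}|^2+2\operatorname{avg}_{x\in\Lambda}\operatorname{dist}(u_x,\mathcal M)^2. \tag{4.3}$$
For $0<|y|_\infty<2^j$ we have $J(\pi_j-\pi_{j-1})\ge c2^{-j\alpha}$. Hence
$$\mathcal F_j-\mathcal F_{j-1}\ge cb_jD_j. \tag{4.4}$$
Keeping only the terms with $|y|\asymp\max\{2^j,1/|p|\}$ gives
$$I_j\ge cb_j\int\min\{1,2^j|p|\}^sd\varrho_u. \tag{4.5}$$

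By stationarity, $\gamma(y)\le CD_j$ for $|y|_\infty\le2^{j-1}$. The triangle inequality extends this to $|y|_\infty\le2^j$. So for every site $x$ of a cube $\Lambda$ of side $2^j$,
$$\nu|u_x-m_{\operatorname{type}(\Lambda)}|^2\le CD_j. \tag{4.6}$$
Finally, fix $0<\delta<1$ with $2^{d+2}\delta<|m_i-m_{i'}|^2$ for $i\ne i'$. For cubes $\Lambda'\subset\Lambda$,
$$\Delta(\Lambda)<2^d\delta\,|\Lambda'|/|\Lambda|\quad\Longrightarrow\quad\operatorname{type}(\Lambda')=\operatorname{type}(\Lambda). \tag{4.7}$$

Now take cyclic tilings with $L=2^k$ and $\log\mathcal N\le C_\ell k$. Put
$$R_k=\omega_\Phi(2^k)+C_\ell\big(2^{-k}+k2^{-kd}+\varepsilon k^{1/2}2^{-kd/2}\big).$$
By (3.1), $\sum_{k\ge j}R_k/b_k$ is as small as we wish when $j$ is large and $\Phi$ is close to $\Phi_0$.

Let $\mathcal E_u=\frac12\sum J\gamma$ and $\mathcal G=\mathcal F-\mathcal E_u$. Since $u$ is a local average of $v$, the difference $\mathcal E-\mathcal E_u$ is the energy density of one- and two-body terms bounded by $C_\ell(1+|y|)^{-\alpha-1}$. Lemma 3.1 therefore gives
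$$\sum_E\nu(E)\mathcal G(\nu^E)\le\mathcal G(\nu)+CR_k. \tag{4.8}$$

Transport the values of $u$ together with the spins. The transported field agrees with the true field $u$ of the tiling outside a set of density $C\ell/L$. Using it changes $\mathcal E_u$, $I_j$ and $D_j$ by at most $CR_k$, so we compute with it below. Let $\oplus$ denote addition modulo $L$ in $\Lambda_k$, and let $\tau(y)=\prod_i(1-|y_i|/L)_+$. Then
$$\nu^E|u_0-u_y|^2=\tau(y)\operatorname{avg}_x\mu_E|u_x-u_{x\oplus y}|^2+(1-\tau(y))\operatorname{avg}_{x,x'}\mu_E^{\otimes2}|u_x-u'_{x'}|^2. \tag{4.9}$$
Define
$$B(E)=\mathcal G(\nu^E)+\frac1{2L^d}\sum_{x,x'\in\Lambda_k}J(x-x')\mu_E|u_x-u_{x'}|^2-b_k\operatorname{avg}_x\mu_E\big(\operatorname{dist}(u_x,\mathcal M)^2\big).$$
Since $\tau\le\pi_k$, inequality (4.8) gives
$$\mathcal F_k(\nu)\ge\sum_E\nu(E)B(E)-CR_k. \tag{4.10}$$
For $x\in\Lambda_k$, let $w(x)=\sum_{y\notin\Lambda_k}J(x-y)$. Then $w\ge cb_k$ and $\operatorname{avg}w\le Cb_k$.

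**Lemma 4.4.**

(a) *For any $m\in\mathcal M$,*
$$B(E)\ge\mathcal F(\nu^E)-C\operatorname{avg}_xw(x)\mu_E|u_x-m|^2-CR_k.$$

(b) *For $j<k$,*
$$B(E)\ge\mathcal F_j(\nu^E)+cb_k\,\mu_E(\Delta(\Lambda_k))-Cb_j2^{j-k}-CR_k.$$

(c) *Suppose the mean $\bar u$ of $u$ over $\Lambda_k$ is constant on each $E$. With $\chi(t)=\min\{t^s,t^{s-1}\}$,*
$$\sum_E\nu(E)\mathcal F(\nu^E)\le\mathcal F(\nu)+Cb_k\int\chi(2^k|p|)\,d\varrho_u+CR_k.$$

(d) *If $2^{k-j}\ge2d$, then*
$$D_j(\nu^E)\ge\tfrac12\operatorname{avg}_x\mu_E\big(\Delta(x\oplus\Lambda_j)\big)-CR_k.$$

*Proof.* (a) In (4.9), the pairs with $x+y\in\Lambda_k$ are bounded by the double sum in $B(E)$. Bound every other square by twice the sum of the squared distances to $m$. Each site $x$ then receives weight at most $Cw(x)$. The last term of $B(E)$ obeys the same bound.

(b) With coupling $J\pi_j$, the pairs that wrap around or lie in different blocks contribute at most $C\sum J\pi_j(1-\tau)\le Cb_j2^{j-k}$. For the other pairs, $B(E)$ contains the surplus coupling $J(1-\pi_j)\ge cL^{-\alpha}$. Also $b_j-b_k\ge cb_k$. Apply (4.3).

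(c) Put
$$\Gamma(y)=\nu(u_0\cdot u_y)-\nu|\bar u|^2=\int(\cos p\cdot y-K_L)\,d\varrho_u.$$
After tiling and averaging over $E$, the expectation of $u_0\cdot u_y$ becomes
$$\nu|\bar u|^2+\tau(y)\sum_z\tau(y+Lz)\Gamma(y+Lz).$$
So $\mathcal E_u$ increases by $\sum_y g\Gamma=\int(\hat g(p)-\hat g(0)K_L(p))\,d\varrho_u$, where $g$ is the even function
$$g(y)=J(y)(1-\tau(y)^2)-\tau(y)\sum_{|z|_\infty=1}(J\tau)(y-Lz).$$

Each of these $3^d$ terms is a translate of a function $f$ equal to $J$ times a bounded, $C/L$-Lipschitz function vanishing at $0$. Thus $|f(y)|\le C|y|^{-\alpha}\min\{1,|y|/L\}$, and the discrete gradient of $f$ is at most $C(1+|y|)^{-\alpha}/L$. Splitting the sum at $|y|\asymp|y'|$, we obtain
$$\|g\|_1\le Cb_k,\qquad\|g(\cdot+y')-g\|_1\le C|y'|^{1-s}/L .$$

If $L|p|\ge1$, choose $|y'|\asymp1/|p|$ with $|e^{ip\cdot y'}-1|\ge1$. This gives $|\hat g(p)|\le Cb_k(L|p|)^{s-1}$. If $L|p|\le1$, then $|\hat g(p)-\hat g(0)|\le C|p|^s$, because $g$ is even and equals $J$ for $|y|_\infty\ge L$. With the bounds on $K_L$, in both cases
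$$|\hat g-\hat g(0)K_L|\le Cb_k\chi(L|p|).$$
Add (4.8).

(d) With probability at least $1/2$, the cube $\Lambda_j$ lies in a single block. It then sees a uniformly placed window of the periodized sample. ∎

Partition according to the type of $\Lambda_k$. Then (4.10), Lemma 4.4(a) and (4.6) give
$$0\le\sum_E\nu(E)\mathcal F(\nu^E)\le\mathcal F_k(\nu)+Cb_kD_k(\nu)+CR_k. \tag{4.11}$$

**Lemma 4.5.** *For every $\eta_0>0$ there is $\ell$ such that the model $\mathfrak a_0$ satisfies $\mathcal F_j\ge-\eta_0b_j$ for all large $j$.*

*Proof.* Up to a constant, $\mathcal F_j$ is the free energy of the model with coupling $J\pi_j$ and interaction $\Phi_0+\Phi^j$, where
$$e_{\Phi^j}(\nu)=\tfrac12\sum_yJ(1-\pi_j)\big(\nu|v_0-v_y|^2-\gamma(y)\big)-b_jW .$$
The interaction $\Phi^j$ is reflection invariant. Its one- and two-body coefficients are bounded by $C_\ell(1+|y|)^{-\alpha-1}$ and tend to zero, so $\|\Phi^j\|\to0$.

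Let $\nu_j$ minimize $\mathcal F_j$. By Corollary 4.2 with $t=2^{-j}$ and (3.1),
$$\limsup_j\int\min\{1,2^j|p|\}^2d\varrho_u$$
tends to $0$ as $\ell\to\infty$, where $\varrho_u$ is taken under $\nu_j$.

Limit points of $\nu_j$ minimize $F$, so under them $M_\infty\in\mathcal M$ almost surely. Corollary 4.2 with $t=0$ then shows that $\limsup_jW(\nu_j)$ also tends to $0$ as $\ell\to\infty$. By (4.3), the same holds for $\limsup_jD_j(\nu_j)$. Apply (4.11) to $\nu_j$ and use $R_j=o(b_j)$. ∎

*Proof of Proposition 4.3.* We choose the parameters in the following order:

1. a large $k_0$, and $\delta_1=\delta2^{-k_0d}$;
2. a large $k_1$, depending on $\delta_1$;
3. a small $\eta$, depending on $k_0$ and $k_1$, and $\eta_0=2^{-sk_0}\eta$;
4. $\ell$, as in Lemma 4.5;
5. a large $j_*$ and a small neighborhood of $\mathfrak a_0$.

The constants $c,C$ do not depend on these choices. By Lemma 4.5 and continuity in the model, we can arrange that throughout the neighborhood
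$$\sum_{k\ge j_*}R_k/b_k\le\eta_0,\qquad \mathcal F_j\ge-2\eta_0b_j\quad\text{for }j_*\le j\le j_*+k_0+k_1+2 .$$
Let $k$ lie beyond this range, and assume (H$_j$) for $j_*\le j<k$. Put $k'=k-k_0-1$. By (4.4), every invariant measure satisfies
$$cD_j\le\mathcal F_j/b_j+2\eta\le\mathcal F/b_j+2\eta\qquad(j_*<j\le k). \tag{4.12}$$

*Step 1: mixed cubes are rare.* Let $j_*<j\le k'$ and $K=j+k_0$. Tile at scale $2^K$. Partition by $\bar u$ and by the number $n$ of dyadic subcubes of side $2^j$ with $\Delta\ge\delta$.

Moving such a subcube by at most $c2^j$ leaves $\Delta\ge\delta/2$. Lemma 4.4(d) therefore gives $D_j(\nu^E)\ge cn2^{-k_0d}-C\eta_0$. If $n\ge1$ and $\eta$ is small enough, (4.12) yields
$$\mathcal F(\nu^E)\ge cb_jn2^{-k_0d}.$$
This also holds for $n=0$. Lemma 4.4(c) now gives
$$\nu\big(\Delta(\Lambda_j)\ge\delta\big)\le C\frac{\mathcal F(\nu)}{b_j}+C2^{-sk_0}\int\chi(2^K|p|)\,d\varrho_u+C\frac{R_K}{b_K}. \tag{4.13}$$

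*Step 2: summing over scales.* If $\Delta(\Lambda_j)<\delta$, the $2^d$ dyadic children of $\Lambda_j$ all have its type, by (4.7). Hence
$$D_j\le D_{j-1}+4\nu(\Delta(\Lambda_j)\ge\delta).$$
At the first scale, (4.4) gives $D_{j_*+1}\le C(\mathcal F/b_{j_*+1}+\eta_0)$. Moreover,
$$\sum_{K\le k-1}\chi(2^K|p|)\le C\min\{1,2^{k-1}|p|\}^s.$$
By (4.5) and (H$_{k-1}$), the integral of the right side is at most $C(\mathcal F/b_k+\eta)$. Summing (4.13), we obtain for every invariant $\nu$
$$D_{k'}(\nu)\le C2^{-sk_0}\big(\mathcal F(\nu)/b_k+\eta\big). \tag{4.14}$$

*Step 3: passing to the truncated functional.* To prove (H$_k$), we may assume $\mathcal F_k(\nu)\le0$. Then $D_k(\nu)\le C\eta$ by (4.12). The tilings in (4.11) thus have average excess free energy at most $C\eta b_k$. Apply (4.14) to them.

At least half of the windows $x\oplus\Lambda_{k'}$ do not wrap around. So Lemma 4.4(d) gives $D_{k'}(\nu)\le4\sum_E\nu(E)D_{k'}(\nu^E)+C\eta_0$, and hence
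$$D_{k'}(\nu)\le C2^{-sk_0}\eta. \tag{4.15}$$

*Step 4: closing the induction.* Tile at scale $2^k$, using the events
$$E_*=\{\Delta(\Lambda_k)\ge\delta_1\},\qquad E_i=\{\Delta(\Lambda_k)<\delta_1,\ \operatorname{type}(\Lambda_k)=i\}.$$
Lemma 4.4(b) with $j=k-k_1$, together with (H$_j$), gives
$$B(E_*)\ge b_k\big(c\delta_1-2^{sk_1}\eta-C2^{-(1-s)k_1}\big)-CR_k\ge-CR_k ,$$
by the choice of $k_1$ and $\eta$.

On $E_i$, every subcube of side $2^{k'}$ has type $i$, by (4.7). So (4.6) gives, for each $x\in\Lambda_k$,
$$\sum_i\nu\big(|u_x-m_i|^2;E_i\big)\le CD_{k'}(\nu).$$
Now use Lemma 4.4(a), $\mathcal F\ge0$, (4.10) and (4.15):
$$\mathcal F_k(\nu)\ge-Cb_kD_{k'}(\nu)-CR_k\ge-C2^{-sk_0}\eta b_k .$$
For large $k_0$ this is (H$_k$). ∎

## 5 Phase Diagram

*Proof of Theorem 1.1.* By Lemma 2.2 and the uniform convergence of the free energies, $\nu$ minimizes $F$ for $\mathfrak a_0$. It is therefore a mixture of phases. Put $m=\nu(v_0)=\lim\nu_n(v_0)$. We must show that $M_\infty=m$ almost surely under $\nu$.

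In case 1, each $\nu_n$ is ergodic, so Corollary 4.2 with $t=0$ and (3.1) give
$$\lim_{\ell\to\infty}\limsup_n\nu_n|M_\ell-\nu_n(v_0)|^2=0.$$
Hence $\nu|M_\ell-m|^2\to0$.

In case 2, fix a small $\eta$. For large $n$, Proposition 4.3 and (4.4) give $D_j(\nu_n)\le C\eta$ for all $j>j_*$. By the ergodic theorem, $D_j(\nu_n)\to\min_i\nu_n|u_0-m_i|^2$ as $j\to\infty$. So the variance of $u_0$ is at most $C\eta$ under $\nu_n$, and therefore also under $\nu$. Jensen's inequality gives $\nu|M_\infty-m|^2\le C\eta$, and $\eta$ is arbitrary. ∎

*Proof of Theorem 1.2.* Use Theorem 1.1 and compactness to choose $\rho$ and the neighborhood so that every phase has $|\nu(v_0)-m_i|<\eta$ and $|a(\nu)-a_i|<\eta$ for some $i$. Call it a phase of class $i$. This proves assertion 1.

With $F$ the free energy of $\mathfrak a$, define for all $\lambda\in\mathbb R^{N-1}$
$$P_i(\lambda)=\max\{\lambda\cdot a(\nu)-F(\nu):\ |a(\nu)-a_i|\le\eta\}\le P(\lambda).$$
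Let $|\lambda|\le\rho$. If a phase of class $i$ exists, then $P_i(\lambda)=P(\lambda)$ by Lemma 2.2. In particular, $P=\max_iP_i$ there.

Conversely, suppose $P_i(\lambda)=P(\lambda)$. A maximizer then satisfies $a(\nu)\in\partial P(\lambda)$. If no phase had class $i$, Lemma 2.2 would place $a_i$ within $2\eta$ of the convex hull of the other $a_j$. For small $\eta$, this contradicts affine independence. Assertion 2 follows with $f_i=P_i-P_N$.

Each function $P_i(\lambda)-a_i\cdot\lambda$ is $\eta$-Lipschitz. So $(f_i)_{i<N}$ is a $C\eta$-Lipschitz perturbation of the invertible linear map $\lambda\mapsto((a_i-a_N)\cdot\lambda)_{i<N}$. By the contraction principle, it is a bi-Lipschitz homeomorphism.

Finally, the $P_i$ are Lipschitz in $\mathfrak a$, uniformly in $\lambda$, and they all agree at $\mathfrak a=\mathfrak a_0$, $\lambda=0$. The claims about $\lambda^*$ follow. ∎

## 6 Applications: random and deterministic perturbations

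### 6.1 Random field

*Proof of Theorem 1.3.* Take $v$ to be the centered simplex or polygon. Then $v_x\cdot v_y$ is a positive semidefinite function of the spins, so Ginibre's inequalities apply [16; 1, Section 2]. With monochromatic boundary conditions, its expectation increases with the couplings and decreases with the volume.

Fix $\beta_c<\beta'<\beta$. Let $\mu$ be the monochromatic state at $\beta'$ and $\varepsilon=0$, and put $m^*=|\mu(v_0)|>0$. Let $\nu$ be any phase at $\beta$ and $\varepsilon=0$.

Fix $y\ne0$. Let $P(t)$ be the pressure after lowering by $t$ the coefficient of each $v_x\cdot v_{x+y}$ in $-\beta H$. For small $t>0$, all couplings still dominate those at $\beta'$. Computing with monochromatic boundary conditions gives
$$P(0)-P(t)\ge t\,\mu(v_0\cdot v_y).$$
The variational principle gives $P(0)-P(t)\le t\,\nu(v_0\cdot v_y)$. Thus $\nu(v_0\cdot v_y)\ge\mu(v_0\cdot v_y)$ for all $y$, and so
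$$|\nu(v_0)|^2=\lim_L\nu|M_L|^2\ge\lim_L\mu|M_L|^2\ge(m^*)^2.$$

By case 1 of Theorem 1.1, for small $\varepsilon$ every phase has magnetization of norm at least $m^*/2$. Apply the color symmetries simultaneously to spins and fields; they preserve the set of phases. A nonzero magnetization has $q$ distinct images under the rotations of the clock model. It has at least $q$ under the permutations of the Potts model.

For almost every $h$, the corresponding conditional Gibbs measures are concentrated on different values of $M_\infty$. They are therefore mutually singular. ∎

### 6.2 Restoring coexistence by a uniform field

Pfister [21] proved that, for ferromagnetic abelian models, the monochromatic states are the only ergodic Gibbs measures whenever the pressure is differentiable in $\beta$. This excludes at most countably many $\beta$. For the Potts model at any other $\beta>\beta_c$, the set $\mathcal M$ consists of the $q$ vertices of a simplex. Theorem 1.2 then gives the following.

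**Corollary 6.1.** *Let $d<\alpha<d+1$. For all but countably many $\beta>\beta_c$, add to the Potts model any sufficiently small perturbation. If $\alpha<3d/2$, it may include a weak random field whose law has no color symmetry. Then there is exactly one small uniform field, modulo constants, at which phases near all $q$ original magnetizations coexist.*

## 7 Concluding Remarks

In one dimension the ranges of exponents are optimal. At $\alpha=2$, the Ising chain is magnetized at $\beta_c$ [3] and has only the plus and minus phases there [23]. At every higher temperature its magnetization vanishes, so Theorem 1.1 fails. For $\alpha\ge3/2$, a random field destroys the order of the chain [4].

In two dimensions, a random field destroys the order of the Ising model for $\alpha>3$ [4]. Theorem 1.3 thus misses only the endpoint $\alpha=3$, where Ising order at low temperature is known [9]. The ferromagnetic sign is also essential: an antiferromagnetic tail with $d<\alpha\le d+1$ destroys the magnetization of the nearest-neighbor Ising model [7].

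We have not treated $\alpha\ge d+1$. For $\alpha>d+1$ the tail no longer dominates the surface cost of cutting out a block. We also do not know whether the reference model has to be reflective; in Theorem 1.2 this is used only through Lemma 4.5. Finally, the results distinguish phases only macroscopically. They do not exclude that a perturbation splits one phase into several with nearly equal magnetizations.
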